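# Gibbs states and multi-point height probabilities of the elliptic SOS model for every crossing parameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** Levy-Bencheton and Terras derived multiple integrals for the multi-point height probabilities of the cyclic SOS model. Their derivation needs a rational crossing parameter and an unproved description of the dominant eigenvectors. We remove both restrictions. For every real crossing parameter in (0,1), every temperature and every anisotropy, we construct exponentially mixing Gibbs measures whose finite-dimensional distributions are all given by explicit integrals. In the cyclic case η = r/L we prove that the transfer matrix has exactly 2(L−r) dominant eigenvalues and a uniform gap, and we identify the limit of the torus measures. The main new tool is an operator-norm bound on the remainder in the inversion identity.

## 1. Model and results

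### 1.1 The model

Fix $\varepsilon>0$, $\eta\in(0,1)$, $u_0\in(0,1)$ and $s_*\in\mathbb R$. Put $\ell=1/\eta$, $\varpi=\pi/\varepsilon$ and $\mathbb S=s_*+\mathbb Z$. For $\lambda>0$ let
$$[u]_\lambda=\sum_{\nu\in\mathbb Z+1/2}(-1)^{\nu-1/2}e^{-\varepsilon\lambda\nu^2+2\varepsilon\nu u},\qquad \{u\}_\lambda=\sum_{\nu\in\mathbb Z+1/2}e^{-\varepsilon\lambda\nu^2+2\varepsilon\nu u}.$$
An omitted subscript means $\lambda=\ell$. The function $[u]_\lambda$ is odd, its zeros are simple and form the lattice $\lambda\mathbb Z+i\varpi\mathbb Z$, and
$$[u+i\varpi]_\lambda=-[u]_\lambda,\qquad [u+\lambda]_\lambda=-e^{2\varepsilon u+\varepsilon\lambda}[u]_\lambda,\qquad [u+i\varpi/2]_\lambda=i\{u\}_\lambda. \tag{1}$$
Up to a common constant, $\vartheta(u)=e^{-\varepsilon\eta u^2}[u]$ and $\chi(u)=e^{-\varepsilon\eta u^2}\{u\}$ are the Jacobi functions $\theta_1(\eta u;\tau)$ and $\theta_4(\eta u;\tau)$, with $\tau=i\pi\eta/\varepsilon$.

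A configuration is a map $h:\mathbb Z^2\to\mathbb S$ that changes by $\pm1$ along edges. A face with heights $a,b,c,d$ at its SW, SE, NE, NW corners has weight $W(a,b,c,d|u_0)$, where
$$W(a,a\pm1,a\pm2,a\pm1|u)=\frac{\vartheta(1-u)}{\vartheta(1)},\qquad W(a,a\pm1,a,a\pm1|u)=\frac{\chi(a\pm u)}{\chi(a)},$$
$$W(a,a\pm1,a,a\mp1|u)=\frac{\vartheta(u)}{\vartheta(1)}\,\frac{\sqrt{\chi(a+1)\chi(a-1)}}{\chi(a)}. \tag{2}$$
These are the positive weights of Pearce and Seaton [PS]. Zero temperature is $\varepsilon\to\infty$, and $\varepsilon\to0$ gives the critical six-vertex model.

If $\eta=r/L$ in lowest terms, the weights are $L$-periodic. The *cyclic model* has heights modulo $L$, with increments summing to zero around each face.

### 1.2 Previous results

Pearce and Seaton [PS] computed the one-point probabilities of the cyclic model by corner transfer matrices. Pearce and Batchelor [PB] studied its spectrum by the Bethe ansatz.

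Levy-Bencheton and Terras [LT] obtained multi-point integrals for $\eta=r/L$. They take from [PS, PB] that $2(L-r)$ particular Bethe states with condensing roots are the dominant ones. They also restrict the column parameters met by the path to possibly shifted row parameters. On a homogeneous lattice this means $u_0\in\{0,1\}$.

Integrals of the same kind arise from the free-field approach to the restricted and unrestricted SOS models [LuP, LaP]. That approach postulates the identification of lattice objects with vertex operators.

The closest rigorous results I know concern the trigonometric case:

- Kozlowski [K] proved condensation of Bethe roots, and hence the ground-state correlation formulas, for the XXZ chain.
- Glazman and Peled [GP] constructed the flat Gibbs states of the antiferroelectric six-vertex model.
- D'Alimonte [D] proved that the one-site law of the isotropic flat state is a discrete Gaussian. According to [D, §1.5], identifying the subdominant Bethe state was open even for the six-vertex model.

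### 1.3 New results

Let $t\in\mathbb S$, and let $\mathbf s=(s_0,\dots,s_m)$ be a sequence in $\mathbb S$ with $\alpha_j=s_j-s_{j-1}=\pm1$. Set
$$p_t(s)=\frac{2e^{-\varepsilon(s-t)^2}\{s\}}{\{0\}_1\{t\}_{\ell-1}},$$
$$J_t=\frac{\displaystyle\prod_{j=1}^m [0]_1'\,e^{-2\varepsilon(s_0-t)(u_j-w_j)}\frac{\{s_{j-1}+u_j-w_j\}}{\{s_{j-1}\}}}{\prod_{j,k=1}^m[w_j-u_k]_1}\ \prod_{j<k}\frac{[w_j-u_k+\alpha_j][w_k-u_j][w_j-w_k]_1[u_j-u_k]_1}{[w_j-w_k+\alpha_j][u_j-u_k]}.$$
For $0<\operatorname{Re}u_j<1$ define
$$F_t(\mathbf s;\mathbf u)=p_t(s_0)\int J_t\prod_{j=1}^m\frac{-\alpha_j\,dw_j}{2\pi i}, \tag{3}$$
where $w_j$ runs vertically from $(1-\alpha_j)/2$ to $(1-\alpha_j)/2+i\varpi$. The integrand is $i\varpi$-periodic in every variable, and its singularities on the contours are removable. Finally, put
$$\delta_*=\tfrac12\min(1,\ell-1),\qquad \varrho=\Big(1-\frac{\sin(\pi u_0)\sin(\pi\delta_*)}{\cosh^2(\pi^2/4\varepsilon)}\Big)^{1/2}<1 .$$

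**Theorem 1.** *Let $\eta\in(0,1)$ be arbitrary. Then $F_t$ extends holomorphically to a neighbourhood of $\{0\le\operatorname{Re}u_j\le1\}$. There are pairwise distinct Gibbs measures $\mu_g$ for the weights (2), indexed by $g=(t,\varsigma)\in\mathbb S\times\mathbb Z/2$, with the following properties.*

*(a) Let $z_0,\dots,z_m$ be a lattice path with steps right, up or left. Put $u_j=0$, $u_0$ or $1$ according to the $j$-th step. If $z_0=(a,b)$, then*
$$\mu_g\big(h(z_j)=s_j,\ 0\le j\le m\big)=\mathbf 1[s_0-s_*\equiv\varsigma+a+b \bmod 2]\ F_t(\mathbf s;\mathbf u). \tag{4}$$

*(b) If the supports of bounded local functions $f,f'$ are separated by a horizontal or vertical strip of width $R$, then*
$$|\mu_g(ff')-\mu_g(f)\mu_g(f')|\le\varrho^R\|f\|_\infty\|f'\|_\infty. \tag{5}$$

A path as in (a) can visit every site of a box, so (4) gives all finite-dimensional distributions. In particular, the height has Gaussian tails for every $\varepsilon>0$, even when the weights are only quasi-periodic in the height.

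**Theorem 2.** *Let $\eta=r/L$ in lowest terms, with $L\ge3$. Let $T$ be the row transfer matrix of the cyclic model on a circle of even length $N$.*

*(a) As $N\to\infty$, exactly $2(L-r)$ eigenvalues of $T/\|T\|$ equal $\pm1+O(e^{-cN})$, half with each sign. All others have modulus at most $\varrho+o(1)$.*

*(b) The reduction $\bar\mu_g$ of $\mu_g$ modulo $L$ depends only on the class of $g$ in $\mathcal G=(\mathbb S\times\mathbb Z/2)/\mathbb Z(L-r,L)$. This gives $2(L-r)$ distinct Gibbs measures of the cyclic model.*

*(c) As even $M,N\to\infty$ in any manner, the measure on the $N\times M$ torus converges to $|\mathcal G|^{-1}\sum_{g\in\mathcal G}\bar\mu_g$.*

The shape of the integrand is due to [LT, LuP]. Summing (3) over heights modulo $L$ turns its Gaussian into a theta function, as in [LT]. What is new is the proof that the integrals are the marginals of Gibbs measures for all $\eta$ and $u_0$, together with (5) and Theorem 2. I do not claim that there are no other Gibbs measures.

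**Corollary 3.** *For all $\varepsilon>0$ and $0<u_0<1$, consider the six-vertex height function with weights $\sinh\varepsilon(1-u_0)$, $\sinh\varepsilon u_0$, $\sinh\varepsilon$. It has Gibbs measures satisfying (4) and (5) with $t=s_*=0$, $\delta_*=1/2$, and the replacements*
$$[x]\to\sinh\varepsilon x,\qquad \{s+x\}/\{s\}\to e^{\varepsilon x},\qquad p_t(s)\to2e^{-\varepsilon(s-1/2)^2}/\{0\}_1 .$$

For $m=0$ and $u_0=1/2$ this is the law found in [D].

The model-specific results used without proof are the local identities (6)–(7) and the finite-size algebraic identities (B1)–(B3) of §4.1.

## 2. The inversion identity in operator norm

In §§2–5, $\eta=r/L$ with $L\ge3$, and $N=2n$. Constants $C,c>0$ do not depend on $N$. We write $A\approx B$ for $A-B=O(e^{-cN})$.

A row state is a path $\sigma=(\sigma_0,\dots,\sigma_N)$ in $\mathbb S$ with steps $\pm1$ and *winding* $\sigma_N-\sigma_0\in L\mathbb Z$, taken modulo a global shift by $L$. For $\alpha=\pm1$ let
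$$T_\alpha(u)(\sigma,\sigma')=\mathbf 1[\sigma'_0=\sigma_0+\alpha]\prod_{j=0}^{N-1}W(\sigma_j,\sigma_{j+1},\sigma'_{j+1},\sigma'_j|u),\qquad T(u)=T_+(u)+T_-(u).$$
These matrices preserve the winding. The matrix $T(0)=T(1)^{-1}$ is the translation.

Let $X_j(u)$ act on open paths by changing the $j$-th height from $b$ to $d$ with weight $W(a,b,c,d|u)$, where $a,c$ are the neighbouring heights. The weights are symmetric under $a\leftrightarrow c$ and under $b\leftrightarrow d$, and $X_j(0)=1$. The standard identities [B, PS] are
$$X_{j+1}(u)X_j(u+v)X_{j+1}(v)=X_j(v)X_{j+1}(u+v)X_j(u),\qquad X_j(u)X_j(-u)=\rho(u), \tag{6}$$
$$W(a,b,c,d|1-u)=\sqrt{\frac{\chi(b)\chi(d)}{\chi(a)\chi(c)}}\ W(b,c,d,a|u), \tag{7}$$
where $\rho(u)=\vartheta(1-u)\vartheta(1+u)/\vartheta(1)^2$. They imply that the $T(u)$ commute and that $T(u)^*=T(1-\bar u)$. Each winding sector therefore has an orthonormal joint eigenbasis.

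Let $W^0$ be (2) with $[\,\cdot\,]$ and $\{\cdot\}$ in place of $\vartheta$ and $\chi$. Then
$$W=e^{\varepsilon\eta u(1-u)-\varepsilon\eta uE}\,W^0,\qquad E=\tfrac12(b^2+d^2-a^2-c^2). \tag{8}$$
Along a row of winding $w$, the values of $E$ sum to $-\alpha w$. Hence $\hat T(u)=e^{-N\varepsilon\eta u(1-u)}T(u)$ satisfies $\hat T(u+i\varpi)=(-1)^{\eta w}\hat T(u)$, and
$$Y(u)=\rho(u)^{-N}T(u)T(u+1)-1$$
is $i\varpi$-periodic. It is holomorphic for $|\operatorname{Re}u|\le\delta_*$.

It is classical that $Y$ is a fused transfer matrix [BR]. The inversion relation method neglects it and classifies eigenvalues by their zeros [KZ]. The next estimate justifies this for all eigenvectors at once.

**Proposition 4.** *For $|\operatorname{Re}u|\le\delta_*$,*
$$\|Y(u)\|\le C\prod_{k\in\mathbb Z}\Big|\tan\frac{\pi(u+ik\varpi)}{4\delta_*}\Big|^N. \tag{9}$$
*The constant $C$ is independent of $N$ and $s_*$. For any $\varepsilon_0>0$, it can be chosen with $\log C=O(\varepsilon)$ on $\varepsilon\ge\varepsilon_0$.*

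*Proof.* First let $\eta<1/2$, so that $\delta_*=1/2$. On paths with $N+2$ steps put
$$M_j=X_j(u)X_{j+1}(u+1),\qquad \mathbb M=M_N\cdots M_1,\qquad S_j=X_j(-1).$$
Then $T(u)T(u+1)$ is the partial trace of $\mathbb M$ that identifies the last two steps of the row index with the first two steps of the column index. This partial trace is a sum of four submatrices.

When $a\ne c$, the operator $S_j$ is the scalar $\vartheta(2)/\vartheta(1)>0$. When $a=c$, it is a positive semidefinite matrix of rank one, with kernel spanned by $(\sqrt{\chi(a+1)},\sqrt{\chi(a-1)})$. Let $\Pi_j$ be the orthogonal projection onto $(\ker S_j)^\perp$.

Let $\iota_j$ insert an excursion $a,b,a$, with $b$ at position $j$ and coefficient $\sqrt{\chi(b)/\chi(a)}$. Its image is $\ker S_j$, and $X_j(1)=\iota_j\iota_j^*$. By (7), $X_{j+1}(u+1)\iota_j=X_j(-u)\iota_{j+1}$. Hence
$$M_j\iota_j=\rho(u)\iota_{j+1}.$$
So the kernel block contributes $\rho^N$ times the identity to the partial trace, and $\rho^NY$ is the partial trace of
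$$\Pi_{N+1}\mathbb M\,\Pi_1=(\Pi_{N+1}M_N\Pi_N)\cdots(\Pi_2M_1\Pi_1).$$
At $u=0$ we have $M_j=X_{j+1}(1)$, so every factor vanishes. Thus $Y$ vanishes to order at least $N$ on $i\varpi\mathbb Z$.

On $\operatorname{Re}u=-1/2$ we have $M_j^*=X_{j+1}(-u)X_j(-1-u)$, and (6) gives
$$M_j^*S_{j+1}M_j=X_{j+1}(-u)X_j(-1-u)X_j(u+1)X_{j+1}(u)S_j=|\rho(u)|^2S_j .$$
Therefore $\mathbb M^*S_{N+1}\mathbb M=|\rho|^{2N}S_1$. On this line we get $\|Y\|\le C$, where $(C/4)^2$ bounds the ratios of nonzero eigenvalues of $S_1$. These eigenvalues are $\vartheta(2)/\vartheta(1)$ and $(\chi(a+1)+\chi(a-1))/\chi(a)$. Their logarithms are $O(\varepsilon)$, uniformly in $a$.

Since $Y(u)^*=Y(-\bar u)$, the same bound holds on $\operatorname{Re}u=1/2$. The tangents in (9) are the Blaschke factors of the strip. The maximum principle, applied to matrix elements of $Y$, now gives (9).

Now let $\eta>1/2$. Keep $\tau$ fixed and set $\eta'=1-\eta$, $\eta's_*'=-\eta s_*$ and $\eta'u'=-\eta u$. By (2), $W'(u')=i^{b-d}W(u)$. Hence
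$$T'(u')=\pm DT(u)D^{-1},\qquad D(\sigma)=i^{\sum_{j<N}(\sigma_j-\sigma_0)},$$
with a sign that is constant on each winding sector. Also $T(u+\ell)=T(u)$, because a row contains an even number of faces of the second type in (2). Since $u'+1$ corresponds to $u+1-\ell$, and $\rho'(u')=\rho(u)$, we get $Y'(u')=DY(u)D^{-1}$. The first case applies to $Y'$. ∎

## 3. The spectrum

Let $\Lambda(u)$ be a joint eigenvalue. Its *level* $H$ is its number of zeros in $0\le\operatorname{Re}u\le1$, modulo $i\varpi$. Let $V$ be the span of the eigenvectors of level 0, and $P$ the orthogonal projection onto $V$.

**Proposition 5.** *For large $N$:*

*(a) $\dim V=2(L-r)$, and at most $2L(N+1)^{2H}$ eigenvalues have level $H$.*

*(b) $T(u_0)$ is self-adjoint on $V$.*

*(c) An eigenvalue of level $H\ge1$ satisfies $|\Lambda(u_0)|\le(\varrho+o(1))^H\|T(u_0)\|$, with $o(1)$ uniform in $\Lambda$.*

*Proof.* (a) Fix $\varepsilon_0>0$. For $\operatorname{Re}u=0$ and $\varepsilon\ge\varepsilon_0$, at least $c\varepsilon$ of the tangents in (9) have modulus at most $1-c$. So for all sufficiently large $N$ we have $\|Y(u)\|\le1/2$ on $i\mathbb R$, uniformly in $\varepsilon\ge\varepsilon_0$ and $s_*$. Fix such an $N$. Then no eigenvalue vanishes on $\operatorname{Re}u\in\{0,1\}$.

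Along any convergent sequence of parameters $(\varepsilon,s_*)$, a subsequence of the orthonormal eigenbases converges. By the argument principle, the multiplicity of each level is constant and $P$ is continuous. We may therefore choose $s_*$ with $\eta\mathbb S\cap\mathbb Z=\emptyset$ and let $\varepsilon\to\infty$, keeping $\varepsilon u\in i[0,\pi]$.

Put $\mathsf m(a)=2\lfloor\eta a\rfloor+1-2\eta a$. Keeping the largest terms of the theta series, we find that the first two weights in (2), multiplied by $e^{-\varepsilon\eta u(1-u)}$, tend to
$$e^{\varepsilon u(\eta-1)}\qquad\text{and}\qquad e^{\varepsilon u(\pm\mathsf m(a)-\eta)} .$$
By (6) the normalised $X_j(u)$ is asymptotically unitary, so the third weight tends to 0.

Call an edge $ab$ *steep* if $\lfloor\eta a\rfloor\ne\lfloor\eta b\rfloor$, and *flat* otherwise. Of the $L$ edges modulo $L$, exactly $r$ are steep. Define the cost of a two-step path $a,b,c$ as half its number of steep edges if $a=c$, and half its number of flat edges if $a\neq c$. With $\mathsf f(a,b)=(b-a)(\mathsf m(a)+\mathsf m(b))/4$, both limits above equal
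$$\exp\big(\varepsilon u\,(\mathsf f(a,b)-\mathsf f(b,c)-\operatorname{cost}(a,b,c))\big).$$
Thus $\hat T(u)\to e^{-\varepsilon u\mathsf H}T(0)$, where $\mathsf H$ is the diagonal matrix of total costs.

Take a subsequence along which the eigenbases converge. For an eigenvector whose limit has cost $H$, the argument of the eigenvalue $\hat\Lambda$ of $\hat T$ changes by $-\pi H$ along $i[0,\varpi]$. Since $\hat\Lambda(1+iy)=\overline{\hat\Lambda(iy)}$, its level is $H$. Levels and costs therefore have the same multiplicities.

Consider the rule "turn back after a flat edge, go straight after a steep edge". Each violation costs at least $1/2$. A path is determined by its first edge and the set of its violations, which gives the bound $2L(N+1)^{2H}$.

A path of cost 0 either oscillates on one flat edge or goes straight through steep edges only. The latter is impossible, since it would cross all $L$ edges. So there are $2(L-r)$ paths of cost 0.

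(b) Let $\mathsf R$ be the reflection $j\mapsto-j$ of the row. By (7), $\mathsf RT(u)\mathsf R=T(1-u)$, so $\mathsf R$ preserves $V$. The integer $\operatorname{tr}(\mathsf RP)$ is continuous in the parameters. It equals $\dim V$ at $\varepsilon=\infty$, because the oscillating paths are reflection invariant. Hence $\mathsf R=1$ on $V$, and there $T(u_0)=T(1-u_0)=T(u_0)^*$.

(c) Fix $0<\delta<\delta_*$. By (9), $\Lambda(u)\Lambda(u+1)\rho(u)^{-N}\approx1$ for $|\operatorname{Re}u|\le\delta$. So the zeros $z$ of $\Lambda$ in the strip satisfy $\delta<\operatorname{Re}z<1-\delta$.

If $\Lambda_*$ has level 0, then $\Lambda/\Lambda_*$ is bounded and holomorphic in the strip, and has modulus $\approx1$ on its boundary. Choose the $H$ zeros $z=x+iy$ with $|y|\le\varpi/2$. Their Blaschke factors satisfy
$$\Big|\frac{\sin\frac\pi2(u_0-z)}{\sin\frac\pi2(u_0+\bar z)}\Big|^2=1-\frac{2\sin\pi u_0\,\sin\pi x}{\cosh\pi y-\cos\pi(u_0+x)}\le1-\frac{\sin\pi u_0\,\sin\pi\delta}{\cosh^2(\pi\varpi/4)} .$$
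Apply the maximum principle and let $\delta\uparrow\delta_*$. ∎

## 4. Bethe vectors

### 4.1 Algebraic input

Let $W^\flat$ have the weights $[1-u]$, $[1]\{a\pm u\}/\{a\}$ and $-[u]\{d\}/\{a\}$, in the order of (2). Up to the factor $[1-u]$, these are the weights of [LT′, LT] for the theta function $[\,\cdot\,]$, with spectral parameter $-u$ and dynamical parameter $a+i\varpi/2$.

We have $W^0=[1]^{-1}i^{b-d}(\{b\}/\{d\})^{1/2}W^\flat$. On $\mathbb S$-valued paths of winding zero, this gives
$$\hat T_\alpha(u)=(-1)^n[1]^{-N}\,G\,T^\flat_\alpha(u)\,G^{-1},\qquad G(\sigma)=D(\sigma)\prod_{j<N}\{\sigma_j\}^{1/2}. \tag{10}$$

Let $\mathsf B(u)$ be the $W^\flat$ row operator with $\sigma'_0=\sigma_0-1$ and $\sigma'_N=\sigma_N+1$. Let $\mathsf C(u)$ be the one with the opposite signs. Let $|0\rangle$ be the indicator of the paths with all steps $+1$. Write $\hat s=\sigma_0$, and let $\delta_s$ be the projection onto $\sigma_0=s$.

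For $v=(v_1,\dots,v_n)$ put $|v|=\sum v_j$ and $Q_v(u)=\prod_j[u-v_j]$. Define
$$|v\rangle=\prod_{j=1}^n\{\hat s-j\}^{-1}\prod_j\mathsf B(v_j)|0\rangle,\qquad \psi_y=\omega_y^{\hat s-s_*}|y\rangle,$$
$$\langle x|=\langle0|\prod_j\mathsf C(x_j)\ \omega_x^{s_*-\hat s}\prod_{j=0}^{n-1}\{\hat s+j\}.$$
Set $a_+(u)=[1-u]^N$, $a_-(u)=[u]^N$ and
$$A_\pm(u)=\omega_y^{\pm1}a_\pm(u)Q_y(u\pm1),\qquad \mathfrak a=A_-/A_+,\qquad \Lambda_y=(A_++A_-)/Q_y .$$
The Bethe equations for distinct roots $y_j$ are $\mathfrak a(y_j)=-1$. We use three published identities.

**(B1)** [FV; LT′, §2]. At a solution of the Bethe equations, $T^\flat(u)\psi_y=\Lambda_y(u)\psi_y$ and $\langle y|T^\flat(u)=\Lambda_y(u)\langle y|$.

**(B2)** [LT, §4]. With $v^+=v\cup\{u\}$,
$$T^\flat_\alpha(u)|v\rangle=\sum_{w\in v^+}\frac{\{\hat s+u-w\}}{\{\hat s\}}\ \frac{a_\alpha(w)Q_v(w+\alpha)}{\prod_{w'\in v^+\setminus w}[w-w']}\ |v^+\setminus w\rangle .$$

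**(B3)** [LT′, Proposition 3.1 and the remark following it]. Let $(x,\omega_x)$ solve the Bethe equations, let $\gamma$ be generic, and put $U=|v|-|x|$. Define
$$P_i(w)=Q_x(w)\frac{[w-x_i+\gamma]}{[\gamma][w-x_i]},$$
$$(\Omega_zP_i)(w)=\Lambda_x(w)P_i(w)-\sum_\pm(z\omega_x)^{\pm1}a_\pm(w)P_i(w\pm1).$$
Let $\mathcal L_s$ be the linear functional with $\mathcal L_s(z^k)=\{s+\gamma-k\}/\{s-k\}$. Then
$$\langle x|\delta_s|v\rangle=c_x\,\omega_x^{s_*-s}\,\frac{\{s\}[\gamma+U]}{\{s+\gamma+U\}[\gamma]}\ \mathcal L_s\Big(\frac{\det(\Omega_zP_i)(v_j)}{\det P_i(v_j)}\Big). \tag{11}$$
The constant $c_x$ depends only on $(x,\omega_x)$, and is nonzero if all $a_\pm(x_j)\neq0$.

To recover the printed form of (B3), expand the numerator multilinearly. This gives the sum over pairs of subsets in [LT′]. The denominator is evaluated by Frobenius' formula
$$\det_{k\times k}\frac{[a_i-b_j+\gamma]}{[a_i-b_j][\gamma]}=\frac{[\gamma+|a|-|b|]}{[\gamma]}\ \frac{\prod_{i<j}[a_i-a_j][b_j-b_i]}{\prod_{i,j}[a_i-b_j]}. \tag{12}$$

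The $P_i$ form a basis of the $n$-dimensional space of entire functions with the multipliers of $\prod_j[w-q_j]$, where $|q|=|x|-\gamma$. Any other basis gives the same ratio in (11).

These identities hold for generic crossing parameter and inhomogeneities. By continuity they hold at every Bethe solution with nonzero Jacobian, which includes those constructed next.

### 4.2 Construction of the roots

Write $u=\frac12+\frac{i\beta}{2\varepsilon}$ and
$$\Phi(\beta)=\beta+\sum_{k\ne0}\frac{e^{ik\beta}}{ik\cosh\varepsilon k}.$$
Poisson summation shows that $\Phi'>0$ on $\mathbb R$. Fix a small $\delta_0>0$, so that in particular $\operatorname{Re}\Phi'\ge c$ on $|\operatorname{Im}\beta|\le\delta_0$.

Let $f$ be $2\pi$-periodic, real on $\mathbb R$ and holomorphic on that strip, with $f,f'=O(1)$ there. Put $\Psi=n\Phi+f$. For real $\theta$, define $\beta_1,\dots,\beta_n$ by
$$\Psi(\beta_j)=\theta+\pi(2j-n-1).$$
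For $q$ periodic and holomorphic on a fixed strip around $\mathbb R$,
$$\sum_j\frac{q(\beta_j)}{\Psi'(\beta_j)}=\int_0^{2\pi}q\,\frac{d\beta}{2\pi}+O(e^{-cN}\sup|q|). \tag{13}$$
This is the residue theorem for $q/(1+(-1)^ne^{i(\Psi-\theta)})$.

We need one consequence of (13). Let $K(\beta)=\sum_kK_ke^{-ik\beta}$ be holomorphic near $\mathbb R$, with all $K_k\ne-1$. Let
$$\mathcal H_{ij}=\delta_{ij}+K(\beta_j-\beta_i)\,(1+O(e^{-cN}))/\Psi'(\beta_j).$$
Then
$$\det\mathcal H\approx\prod_k(1+K_k),\qquad \|\mathcal H^{-1}\|_{\infty\to\infty}\le C. \tag{14}$$
Indeed, apply (13) in each variable to the terms of the Fredholm expansion. By Hadamard's inequality the $k$-th term has error at most $C^kk^{k/2}e^{-cN}/k!$. The same expansion for first minors shows that the entries of $\mathcal H^{-1}-1$ are $O(1/N)$.

A *label* is a pair $(\theta^\circ,\kappa)\in[0,2\pi)\times\{\pm1\}$ with $e^{i(L-r)\theta^\circ}=\kappa^L$. There are $2(L-r)$ labels.

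**Lemma 6.** *For large $N$, each label gives a Bethe solution $y_j=\frac12+\frac{i\beta_j}{2\varepsilon}$ with nonzero Jacobian and the following properties.*

*(a) The $\beta_j$ are as above, with $f\approx0$ and $\mathfrak a=(-1)^ne^{i(\Psi-\theta)}$. Also $\sum\beta_j\approx\theta^\circ$ and $\omega_y\approx\kappa e^{i\theta^\circ}$. The vectors $G\psi_y$ and $\langle y|G^{-1}$ are $L$-periodic.*

*(b) On a fixed strip around $\operatorname{Re}u=\frac12$, the function $\Lambda_y$ has no zeros. For two such solutions, $\Lambda_y/\Lambda_x\approx\kappa_x\kappa_y$ there.*

*(c) Suppose the vectors $\psi_y$ are nonzero, and let $0<\delta<\delta_*$. Then $\mathfrak a\approx0$ on closed substrips of $-\delta\le\operatorname{Re}u<\frac12$, and $1/\mathfrak a\approx0$ on closed substrips of $\frac12<\operatorname{Re}u\le1+\delta$. Moreover (b) holds on $-\delta\le\operatorname{Re}u\le1+\delta$.*

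*Proof.* (a) For $0<a<\ell$, the triple product formula gives $[a+\frac{i\beta}{2\varepsilon}]/[a-\frac{i\beta}{2\varepsilon}]=e^{i\Theta_a(\beta)}$, where
$$\Theta_a(\beta)=\beta+\sum_{k\neq0}\Theta_{a,k}\frac{e^{ik\beta}}{ik},\qquad \Theta_{a,k}=\frac{e^{-2\varepsilon|k|a}-e^{-2\varepsilon|k|(\ell-a)}}{1-e^{-2\varepsilon|k|\ell}} .$$
One checks that $1+\Theta_{1,k}=2\Theta_{1/2,k}\cosh\varepsilon k\ge c$, and that
$$\mathfrak a=(-1)^n\omega_y^{-2}\exp i\Big(N\Theta_{1/2}(\beta)-\sum_j\Theta_1(\beta-\beta_j)\Big). \tag{15}$$

Consider the compact convex set of pairs $(\theta,f)$ with
$$|\theta-\theta^\circ|\le1,\qquad f=\sum_{k\ne0}f_k\frac{e^{ik\beta}}{ik},\qquad f_{-k}=\bar f_k,\qquad |f_k|\le e^{-2\delta_0|k|}.$$
Apply (13) to $e^{-ik\beta}\Psi'$, and to $(\Psi-n\beta)\Psi'$, whose integral is zero. This gives
$$\sum_je^{-ik\beta_j}=\frac n{\cosh\varepsilon k}+f_k+e_k\quad(k\ne0),\qquad \sum_j\beta_j=\theta+e_0,$$
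with $|e_k|\le Ce^{-cN+\delta_0|k|}$. The errors $e_k$ depend continuously on $(\theta,f)$.

Since $\delta_0$ is small, $\Theta_{1,k}=O(e^{-3\delta_0|k|})$. By Schauder's theorem there is, for large $N$, a solution of
$$f_k=-\frac{\Theta_{1,k}\,e_k}{1+\Theta_{1,k}},\qquad \theta=\theta^\circ-\frac{L/2-r}{L-r}\,e_0 .$$
The first equation says that the bracket in (15) equals $\Psi(\beta)+\sum\beta_j$. Put $\omega_y=\kappa e^{i(\theta+\sum\beta_j)/2}$. Then $\mathfrak a=(-1)^ne^{i(\Psi-\theta)}$, so the Bethe equations hold. The second equation gives
$$\omega_y^L=e^{ir\sum\beta_j}. \tag{16}$$
The Jacobian matrix is $\Psi'(\beta_j)\delta_{jk}+\Theta_1'(\beta_j-\beta_k)$. It is invertible by (14).

For periodicity, treat the heights as real variables and shift all of them by $\ell$. By (1), $W^\flat$ is multiplied by $e^{\varepsilon(d-b)+\varepsilon u(b+d-a-c)}$. Over the $n$ rows of $\prod\mathsf B(y_j)|0\rangle$ these factors telescope to
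$$\exp\Big(-2\varepsilon|y|-\varepsilon n^2-\varepsilon\sum_{j<N}(\sigma_j-\sigma_0)\Big).$$
For $\langle0|\prod\mathsf C(y_j)$ the first and third signs are reversed. Including the remaining factors, $G|y\rangle$ is multiplied by $e^{-2\varepsilon|y|+\varepsilon n}=e^{-i\sum\beta_j}$. The left vector, without its power of $\omega_y$, is multiplied by the inverse. Since $L=r\ell$, periodicity follows from (16).

(b) Near $\operatorname{Re}u=\frac12$, the only zeros of $1+\mathfrak a$ are simple zeros at the roots. Hence $\Lambda_y\neq0$ there.

Put $\Xi=|y|-|x|$, so that $2\varepsilon\Xi\approx i(\theta^\circ_y-\theta^\circ_x)$. The function $\log[w]\mp\varepsilon w$ is $i\varpi$-periodic on $0<\pm\operatorname{Re}w<\ell$. By (13),
$$Q_y(u)/Q_x(u)\approx e^{\mp\varepsilon\Xi}\qquad\text{for }0<\pm(\operatorname{Re}u-\tfrac12)<\ell .$$
Just left of the middle line, $\mathfrak a\approx0$. There $\Lambda_y/\Lambda_x\approx(\omega_y/\omega_x)e^{-2\varepsilon\Xi}\approx\kappa_x\kappa_y$. The same holds just right of it, using $A_-$. The maximum principle gives (b).

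(c) Now $\Lambda_y$ comes from an eigenvector of the cyclic model, so Proposition 4 applies:
$$(1+\mathfrak a(u))(1+1/\mathfrak a(u+1))\approx1\qquad(|\operatorname{Re}u|\le\delta). \tag{17}$$
By Schwarz reflection, $1/\mathfrak a(u+1)=\overline{\mathfrak a(-\bar u)}$. Hence $|\mathfrak a|\le3$ on $i\mathbb R$.

The function $\mathfrak a$ is periodic and holomorphic on $-\delta\le\operatorname{Re}u\le\frac12$, and it is exponentially small just left of the middle line. The three-lines theorem gives $\mathfrak a\approx0$ on closed substrips of $0<\operatorname{Re}u<\frac12$. Then (17) gives $\mathfrak a\approx0$ on $\operatorname{Re}u=-\delta$, and the maximum principle fills the gap. Reflection handles the right half, and the proof of (b) now applies on the whole strip. ∎

## 5. Matrix elements

This section follows the strategy of [KMT, LT], with general spectral parameters and with error bounds. We first need two theta identities. Multiplying the series gives, with $z=e^{-2\varepsilon\xi}$,
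$$\{\xi+U\}_1\,[\gamma-\xi]_{\ell-1}=\sum_{k\in\mathbb Z}z^ke^{-\varepsilon k^2-2\varepsilon kU}[\gamma+U+k]. \tag{18}$$

**Lemma 7.**
$$\sum_{k\in\mathbb Z}e^{-\varepsilon k^2-2\varepsilon kU}\frac{[\gamma+U+k]\{s+\gamma-k\}}{[\gamma]\{s+\gamma+U\}\{s-k\}}=\frac{[0]'_{\ell-1}}{[0]'}\sum_{j\in\mathbb Z}\frac{e^{-\varepsilon j^2-2\varepsilon jU}}{\{s-j\}_{\ell-1}} .$$

*Proof.* Shift $s$ by $i\varpi/2$ to replace all braces by brackets, and take $\gamma,U$ generic. Since $\ell$ is rational, both sides are meromorphic in $s$. Both are antiperiodic under $s\mapsto s+i\varpi$. Both are multiplied by $-e^{-2\varepsilon(s+U)-\varepsilon\ell}$ under $s\mapsto s+\ell$; on the right, shift $j$ by one.

The residue of the left side at $s=-\gamma-U$ is proportional to $\sum_ke^{-\varepsilon k^2-2\varepsilon kU}[U+k]$. This vanishes, by (18) at $\gamma=\xi=0$.

At $s=k+l\ell$, the $k$-th term on the left has residue
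$$(-1)^le^{-\varepsilon(k+l)^2-2\varepsilon(k+l)U-\varepsilon(\ell-1)l^2}/[0]' .$$
The term $j=k+l$ on the right has the same residue at the same point. So the difference of the two sides is entire. Its product with $[s+U]$ is an entire elliptic function with a zero, hence vanishes. ∎

Fix $0<\delta<\delta_*$. Call $\mathbf u$ *admissible* if all $\operatorname{Re}u_j\in[-\delta,1+\delta]$ and no two of the numbers $\frac12,\operatorname{Re}u_1,\dots,\operatorname{Re}u_m$ differ by $0$, $1$ or $\ell-1$. For admissible $\mathbf u$ define
$$\mathcal I_j=-\alpha_j\int_{1/2}^{1/2+i\varpi}\frac{dw_j}{2\pi i}+\sum_{k:\ \alpha_j(1/2-\operatorname{Re}u_k)>0}\operatorname*{Res}_{w_j=u_k},\qquad F^{\rm res}_t=p_t(s_0)\,\mathcal I_1\cdots\mathcal I_mJ_t .$$
Near the points involved, the only singularities of $J_t$ are simple poles at $w_j=u_k$. So the operations $\mathcal I_j$ commute.

If all $|\operatorname{Re}u_k-\frac12|<\delta'<\delta_*$, then $\mathcal I_j$ is $-\alpha_j/(2\pi i)$ times the integral on $\operatorname{Re}w_j=\frac12-\alpha_j\delta'$. Increasing $\delta'$ to $\frac12$ crosses no pole. Hence
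$$F_t^{\rm res}=F_t\quad\text{for admissible }\mathbf u\text{ near the middle line.} \tag{19}$$

**Proposition 8.** *For the solutions of Lemma 6 there are nonzero constants $c'_x,c''_y$ such that*
$$c'_xc''_y\,\frac{\langle x|\delta_{s_0}T^\flat_{\alpha_1}(u_1)\cdots T^\flat_{\alpha_m}(u_m)\psi_y}{\prod_j\Lambda_y(u_j)}\approx(\kappa_x\kappa_y)^{s_0-s_*}\sum_{t\in\mathbb S}e^{i(\theta_y^\circ-\theta_x^\circ)(t-s_*)}F^{\rm res}_t(\mathbf s;\mathbf u) \tag{20}$$
*for all $m$, $\mathbf s$ and admissible $\mathbf u$, uniformly in the $\operatorname{Im}u_j$.*

*Proof.* We use Lemma 6(c) only at the points $u_j$, so the case $m=0$ does not need it. That case, with $x=y$, shows $\psi_y\ne0$. Lemma 6(c) is then available for $m\ge1$.

Write $s=s_0$ and $\kappa=\kappa_x\kappa_y$.

*Step 1: the determinants.* Let $v$ be obtained from $y$ by replacing at most $m$ roots $w_b$ by some of the parameters $u_a$. Put $Z=|v|-|y|$, so that $U=\Xi+Z$. The real part of $Z$ takes finitely many values, and we fix a real $\gamma$ that is generic with respect to them.

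Put $\gamma'=\gamma+\Xi$. In (11) use the basis
$$P_i(w)=Q_y(w)\phi(w-y_i),\qquad \phi(w)=\frac{[0]'[w+\gamma']}{[w][\gamma']}.$$
With $\zeta=\kappa z\omega_x/\omega_y\approx e^{-2\varepsilon(\xi+\Xi)}$,
$$(\Omega_zP_i)(w)=\Lambda_x(w)Q_y(w)\phi(w-y_i)-\kappa\sum_\pm\zeta^{\pm1}A_\pm(w)\,\phi(w-y_i\pm1).$$

Divide the column of a root $y_j$ by $\Lambda_x(y_j)Q_y'(y_j)$. At a root, $A_-=-A_+$ and $\Lambda_yQ_y'=A_+\mathfrak a'=-2\varepsilon\Psi'(\beta_j)A_+$. By Lemma 6(b) we obtain the $j$-th column of a matrix $\mathcal H$ as in (14), with kernel
$$\frac1{2\varepsilon}\big(\zeta\phi(w+1)-\zeta^{-1}\phi(w-1)\big),\qquad w=y_j-y_i .$$

Divide the column of a new parameter $u$ by $\Lambda_x(u)Q_y(u)$. By Lemma 6(c) its entries become $\approx b(u-y_i)$, where
$$b(w)=\begin{cases}\phi(w)-\zeta\phi(w+1),&\operatorname{Re}w<0,\\ \phi(w)-\zeta^{-1}\phi(w-1),&\operatorname{Re}w>0.\end{cases}$$

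Expand periodic functions in the basis $2\varepsilon e^{-2\varepsilon kw}$, and put $q=e^{-2\varepsilon}$. The function $\phi$ has residue 1 at 0 and satisfies $\phi(w+\ell)=q^{-\gamma'}\phi(w)$. Its coefficients are therefore $c_k=(1-q^{\gamma'+k\ell})^{-1}$ on $0<\operatorname{Re}w<\ell$, and $c_k-1$ on $-\ell<\operatorname{Re}w<0$. It follows that
$$1+K_k=1+\zeta q^kc_k-\zeta^{-1}q^{-k}(c_k-1)=\frac{(1+\zeta q^k)(1-\zeta^{-1}q^{\gamma'+k(\ell-1)})}{1-q^{\gamma'+k\ell}} .$$
Let $z$ range over a circle of generic radius, so that no $1+K_k$ vanishes. By (14) and the triple product formula,
$$\det\mathcal H\approx C_0\,\frac{\{\xi+\Xi\}_1\,[\gamma-\xi]_{\ell-1}}{[\gamma']},$$
where $C_0>0$ depends only on $\varepsilon$ and $\ell$.

The coefficients of $b$, divided by $1+K_k$, are $(1+\zeta q^k)^{-1}$ for $\operatorname{Re}w>0$ and $(1+\zeta q^k)^{-1}-1$ for $\operatorname{Re}w<0$. At $\zeta=q^{\xi+\Xi}$ these are the coefficients of the single function
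$$\phi_1(w)=\frac{[0]_1'\,\{w+\xi+\Xi\}_1}{[w]_1\{\xi+\Xi\}_1}.$$
By (13) and (14), $\mathcal H^{-1}$ therefore maps the column of $u$ to $\approx(\phi_1(u-y_j))_j$.

By Cramer's rule, the ratio of determinants in (11), divided by $\prod_j\Lambda_x(v_j)$, is
$$\approx\det\mathcal H\ \frac{\det\phi_1(u_a-w_b)}{\det\phi(u_a-w_b)}\approx C_0\,\frac{\{\xi+U\}_1[\gamma-\xi]_{\ell-1}}{[\gamma+U]}\ \mathcal E .$$
Here we used (12) for both determinants, and
$$\mathcal E=\frac{\prod_{a<b}\mathsf e(u_a-u_b)\,\mathsf e(w_a-w_b)}{\prod_{a,b}\mathsf e(u_a-w_b)},\qquad \mathsf e(w)=\frac{[0]'\,[w]_1}{[0]_1'\,[w]} .$$
The roots are $c/N$-separated, so (12) gives $|\det\phi|\ge N^{-C}$. Division by it keeps the errors exponentially small.

*Step 2: the functional $\mathcal L_s$.* The values $\mathcal L_s(z^k)$ grow at most exponentially in $|k|$. The estimate of Step 1 holds on arbitrarily large and small circles. By Cauchy's inequalities we may apply $\mathcal L_s$ to it.

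Use (18), Lemma 7 with $j=s-t$, and $\omega_y/\omega_x\approx\kappa e^{2\varepsilon\Xi}$. With a nonzero constant $C_1$ we get
$$\frac{\omega_y^{s-s_*}\langle x|\delta_s|v\rangle}{C_1c_x\prod_j\Lambda_x(v_j)}\approx\kappa^{s-s_*}\sum_{t\in\mathbb S}e^{2\varepsilon(t-s_*)\Xi}\,p_t(s)\,e^{-2\varepsilon(s-t)Z}\,\mathcal E . \tag{21}$$

*Step 3: the multiple action.* Apply (B2) for $j=m,\dots,1$, and let $w_j$ be the parameter removed at step $j$. The $w_j$ are distinct, and $w_j\in y\cup\{u_j,\dots,u_m\}$.

Since $\mathsf e$ is even and $\mathsf e(0)=1$, inserting a pair $w=u$ does not change $\mathcal E$. We may thus form $\mathcal E$ and $Z=\sum_j(u_j-w_j)$ from all $m$ pairs. Up to an exponentially small relative error,
$$\prod_j\Lambda_x(v_j)=\kappa^n\prod_{j=1}^n\Lambda_y(y_j)\prod_{j=1}^m\frac{\Lambda_y(u_j)}{\Lambda_y(w_j)} .$$
The factor $C_1c_x\kappa^n\prod_j\Lambda_y(y_j)$ is the product of a function of $x$ and a function of $y$. Its inverse defines $c'_xc''_y$.

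The coefficient produced at step $j$, multiplied by $\omega_y^{\alpha_j}/\Lambda_y(w_j)$, is the residue at $w=w_j$ of
$$\frac{A_{\alpha_j}(w)}{A_+(w)+A_-(w)}\cdot\frac{[0]'\,\{s_{j-1}+u_j-w\}}{\{s_{j-1}\}[w-u_j]}\prod_{k>j}\frac{[w-u_k+\alpha_j][w-w_k]}{[w-w_k+\alpha_j][w-u_k]}. \tag{22}$$
Omit the first fraction in (22), set $w=w_j$, take the product over $j$, and multiply by $e^{-2\varepsilon(s-t)Z}\mathcal E$. The result is exactly $J_t$. The restrictions on the $w_j$ can now be dropped, because the factors $[w_j-w_k]_1$ and $[w_k-u_j]$ of $J_t$ annihilate the forbidden terms.

At a root, the first fraction in (22) has residue $-\alpha_j/(2\varepsilon\Psi')$. By (13), the sum over roots becomes the integral in $\mathcal I_j$. At $u_k$, that fraction is $\approx1$ if $\alpha_j(\frac12-\operatorname{Re}u_k)>0$ and $\approx0$ otherwise. This gives the residues in $\mathcal I_j$. The errors are summable over $t$ because $p_t(s)$ has Gaussian decay. ∎

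## 6. Proofs of the theorems

### 6.1 Continuation of $F_t$

Let $\eta\in(0,1)$ be arbitrary. Choose $c_j^-\in(-\delta,0)$ and $c_j^+\in(1,1+\delta)$ so that every choice $\operatorname{Re}u_j\in\{c_j^-,c_j^+\}$ is admissible. These choices remain admissible for nearby $\eta$.

Let $\tilde F_t$ be the Cauchy integral of $F_t^{\rm res}$ over these $2^m$ tori, in the variables $e^{2\varepsilon u_j}$. It is holomorphic for $c_j^-<\operatorname{Re}u_j<c_j^+$.

Both $F_t$ and $\tilde F_t$ are continuous in $\eta$. By the formula for $p_t$, they are $O(e^{-ct^2})$ for fixed $\mathbf s$, and $O(e^{-cs_0^2})$ for fixed $t$ and $m$. These bounds are locally uniform in $\eta$ and $\mathbf u$.

Suppose $\eta=r/L$ with $L\ge3$. By Lemma 6(c), the left side of (20) is periodic and holomorphic for $-\delta\le\operatorname{Re}u_j\le1+\delta$. By Cauchy's formula, (20) holds with $\tilde F_t$ in place of $F_t^{\rm res}$ throughout $c_j^-<\operatorname{Re}u_j<c_j^+$.

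Compare this with (19), and use the $L-r$ labels with $\kappa=1$. Fourier inversion and the identity theorem give
$$\sum_{k\in\mathbb Z}(\tilde F-F)_{t+k(L-r)}=0\qquad(0<\operatorname{Re}u_j<1).$$
Every $\eta$, rational or not, is a limit of rationals with $L-r\to\infty$. Hence $\tilde F_t=F_t$ for every $\eta$. This proves the continuation claimed in Theorem 1. It also proves (20) with $F_t$ for all $0\le\operatorname{Re}u_j\le1$.

### 6.2 The cyclic model

Let $\eta=r/L$ with $L\ge3$, and write $T=T(u_0)$.

By (1), $F_{t+\ell-1}(\mathbf s+\ell;\mathbf u)=F_t(\mathbf s;\mathbf u)$. For a path event $A$ of the cyclic model, define $\bar\mu_g(A)$ by summing the right side of (4) over the lifts $\mathbf s+L\mathbb Z$. This number depends only on the class of $g$ in $\mathcal G$.

The functions $\mathsf x_y(t,\varsigma)=\kappa_y^\varsigma e^{i\theta_y^\circ(t-s_*)}$ form an orthogonal basis of the functions on $\mathcal G$. For a path starting at the origin, the right side of (20) equals
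$$\sum_{g\in\mathcal G}\overline{\mathsf x_x(g)}\,\mathsf x_y(g)\,\bar\mu_g(A). \tag{23}$$

**The dominant eigenvalues.** Take $m=0$ and sum (23) over $s_0$ modulo $L$. Expanding $\{s\}$ shows that $p_t$ sums to 1 on each parity class. So the normalised matrix of pairings between left and right Bethe vectors is $\approx|\mathcal G|\cdot\mathrm{Id}$.

The Bethe vectors are therefore linearly independent. They have level 0 by Lemma 6(c), so they form a basis of $V$ by Proposition 5(a). Theorem 2(a) now follows from $\Lambda_y/\Lambda_x\approx\kappa_x\kappa_y$ and Proposition 5(b),(c).

**Local observables on $V$.** Let $f$ be a local function supported in rows $a,\dots,b$. Let $O_f(\sigma,\sigma')$ be the sum of $f\prod W$ over configurations between these rows, with boundary rows $\sigma$ and $\sigma'$. Define an operator on $V$ by
$$\hat f=T^aPO_fP\,T^{-b}.$$
It does not depend on the choice of $a$ and $b$. Entrywise $|O_f|\le\|f\|_\infty T^{b-a}$, so Theorem 2(a) gives
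$$\|\hat f\|\le(1+o(1))\|f\|_\infty. \tag{24}$$

Since $T(0)^{\pm1}$ are the translations, a path event $A$ starting at the origin has
$$\hat{\mathbf 1}_A=P\,\delta_{s_0}T_{\alpha_1}(u_1)\cdots T_{\alpha_m}(u_m)\,P\prod_jT(u_j)^{-1}.$$
Pass from the normalised Bethe basis to its Fourier transform, indexed by $\mathcal G$. By (10), (20) and (23), the matrix of $\hat{\mathbf 1}_A$ is then $\approx\operatorname{diag}(\bar\mu_g(A))$.

Translating $A$ by one step conjugates $\hat{\mathbf 1}_A$ by $T$ or $T(0)$. In the Bethe basis this multiplies the $(x,y)$ entry by $\approx\kappa_x\kappa_y$, which amounts to $\varsigma\mapsto\varsigma+1$. So the same statement holds for every starting point.

Every local function is a linear combination of indicators of path events. Hence $\bar\mu_g$ extends to a linear functional with
$$\hat f\approx\operatorname{diag}(\bar\mu_g(f))_{g\in\mathcal G}. \tag{25}$$

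**Positivity and the Gibbs property.** Eigenvalues are bounded by the operator norm, so (24) and (25) give $|\bar\mu_g(f)|\le\|f\|_\infty$. Since $\bar\mu_g(1)=1$, the functional $\bar\mu_g$ is a probability measure.

Let $f'$ be the conditional expectation of $f$ given the heights outside a finite set, computed with the weights (2). Then $O_f=O_{f'}$ on any sufficiently large band of rows. Thus $\bar\mu_g$ is a Gibbs measure.

**Vertical mixing.** Let $f$ be supported in rows $a,\dots,0$ and $f'$ in rows $R,\dots,b$. Then
$$\widehat{ff'}-\hat f\,\hat f'=T^aPO_f\,(1-P)T^R\,O_{f'}P\,T^{-b}.$$
By Theorem 2(a), the norm of this operator is at most $(\varrho^R+o(1))\|f\|_\infty\|f'\|_\infty$. By (25), its eigenvalues converge to the covariances under the $\bar\mu_g$. After translation, this proves (5) for $\bar\mu_g$ and horizontal strips. In particular, $\bar\mu_g$ is ergodic under $(2\mathbb Z)^2$.

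**Distinctness.** Completing the square gives
$$p_t(s)=C_t\,\chi(s)\,e^{-\varepsilon(1-\eta)(s-\bar t)^2},\qquad \bar t=t/(1-\eta). \tag{26}$$
Suppose $\bar\mu_{(t,\varsigma)}$ and $\bar\mu_{(t',\varsigma')}$ have the same one-site laws. We may assume $\varsigma=\varsigma'$. For even $L$ the supports force this, and for odd $L$ we choose the representatives so.

Let $L'=\operatorname{lcm}(2,L)$, and let $\Gamma$ be the $L'$-periodisation of $e^{-\varepsilon(1-\eta)s^2}$, which is a theta function. The laws at even and odd sites together show that $\Gamma(s-\bar t)/\Gamma(s-\bar t')$ is constant on $\mathbb S$. By Rolle's theorem, its logarithmic derivative has at least $L'\ge4$ zeros per period. If $\bar t\not\equiv\bar t'\pmod{L'}$, that derivative is an elliptic function of order two, which is impossible. So $\bar t\equiv\bar t'$, and the two classes in $\mathcal G$ coincide.

**The torus.** Let $M\ge N$ be even, and let $f$ be supported in rows $0,\dots,b$. Its expectation is $\operatorname{tr}(O_fT^{M-b})/\operatorname{tr}T^M$. By Proposition 5, the contribution of $V^\perp$ to either trace is at most
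$$C\|T\|^M\sum_{H\ge1}(N+1)^{2H}(\varrho+o(1))^{H(M-b)}=o(\|T\|^M).$$
On $V$, the eigenvalues of $T^M$ are positive by Proposition 5(b), and the largest is $\|T\|^M$. Up to $o(1)$, the expectation is therefore a convex combination of the diagonal entries of $\hat f$ in the Bethe basis. By (25), each of these tends to $|\mathcal G|^{-1}\sum_g\bar\mu_g(f)$.

The weights are invariant under reflection in the diagonal of $\mathbb Z^2$. Taking $M=N$ shows that the limiting mixture is invariant too. The case $M<N$ follows by reflection.

**Horizontal mixing.** By uniqueness of the ergodic decomposition, the diagonal reflection permutes the $\bar\mu_g$. It preserves their one-site laws, so it fixes each of them. This gives (5) for vertical strips.

### 6.3 Arbitrary crossing parameter

Fix $\eta\in(0,1)$ and $g$. Choose rationals $r_k/L_k\to\eta$ in lowest terms with $L_k\to\infty$, keeping $\varepsilon$, $u_0$ and $s_*$ fixed. Regard the corresponding $\bar\mu_g$ as measures on $\mathbb S^{\mathbb Z^2}$, by representing heights in $(-L_k/2,L_k/2]$.

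The Gaussian bounds of §6.1 make these measures tight. They also show that all lifts but one contribute $o(1)$ to a given path event. By continuity of $F_t$ in $\eta$, every path probability converges to the right side of (4). Hence the measures converge to a probability measure $\mu_g$ satisfying (4).

The weights and the rates $\varrho$ converge. So the local Gibbs equations and (5) pass to the limit. The support of $\mu_g$ determines $\varsigma$, and (26) determines $t$. This proves Theorem 1.

For rational $\eta$, the reduction of $\mu_g$ modulo $L$ has the same path probabilities as $\bar\mu_g$, so the two are equal. Together with §6.2, this proves Theorem 2. ∎

**Proof of Corollary 3.** Take $s_*=t=(\ell-1)/2$, subtract $t$ from all heights, and let $\ell\to\infty$. Locally uniformly in $x$,
$$e^{\varepsilon\ell/4}[x]\to2\sinh\varepsilon x,\qquad e^{-\varepsilon\ell/4}\{\ell/2+x\}\to e^{\varepsilon x}.$$
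So the weights (2), the function $p_t$, the integrand $J_t$ and the Cauchy integrals of §6.1 converge as stated. The limiting one-site laws have total mass one, which gives tightness. The limit argument of §6.3 then applies unchanged. ∎
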